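\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\spinc}{\mathfrak{s}}
\newcommand{\spinct}{\mathfrak{t}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\HMto}{\check{\mathit{HM}}}
\newcommand{\HMbar}{\overline{\mathit{HM}}}
\newcommand{\HMarrow}{\overrightarrow{\mathit{HM}}}
\newcommand{\List}{\mathcal{Y}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\Config}{\mathcal{B}}
\newcommand{\Cover}{\widetilde{X}}
\newcommand{\Map}{\mathrm{Map}}

\title[Cutting and Pasting Four-Manifolds]{On Cutting and Pasting Four-Manifolds along Finitely Many Three-Manifolds}
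\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, when $b_2^+=1$, the Seiberg-Witten invariants of large dimension are unchanged by all homologically inessential surgeries along a given three-manifold. We deduce that no finite list of three-manifolds, and in particular no finite list of corks, generates all cork twists of closed four-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Manifolds in this paper are smooth, oriented and connected, and diffeomorphisms preserve orientation. Let $P$ be a compact codimension-zero submanifold in the interior of a four-manifold $X$, with connected boundary $Y$, and let $P'$ be another compact manifold bounded by $Y$. We say that $X'=(X-\mathrm{int}\,P)\cup_Y P'$ is obtained by \emph{surgery along $Y$}. The surgery is \emph{inessential} if $P$ lies in a compact codimension-zero submanifold $B\subset X$, which the surgery turns into $B'\subset X'$, so that the following hold:
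\begin{enumerate}
\item[(I-1)] $b_1(B)=b_1(B')=0$, and the maps $H_2(P;\Q)\to H_2(B;\Q)$ and $H_2(P';\Q)\to H_2(B';\Q)$ vanish;
\item[(I-2)] a torsion $\SpinC$ structure on $Y$ extends over $P$ if and only if it extends over $P'$.
\end{enumerate}
Given a set $\List$ of closed three-manifolds, call two four-manifolds \emph{$\List$-related} if one is turned into the other, up to diffeomorphism, by a finite sequence of inessential surgeries along members of $\List$, taken with either orientation. We prove that a finite set is never enough.

\begin{theorem}
\label{thm:Closed}
For every finite set $\List$ of closed three-manifolds and every $N$, there are closed four-manifolds $X_0,\ldots,X_N$ which are obtained from one another by cork twists, and hence are homeomorphic, but no two of which are $\List$-related.
\end{theorem}

Here a cork is a compact contractible four-manifold with an involution of its boundary, and a cork twist removes it and glues it back by the involution. The theorem puts no bound on the number of surgeries, or on the pieces which are removed and inserted.

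Condition (I-2) follows from (I-1) when $H_1(Y;\Z)$ is torsion-free: then $Y$ has only one torsion $\SpinC$ structure, and it is the restriction of any $\SpinC$ structure on $B$ or $B'$. Thus it is always inessential to replace one integral homology ball by another (take $B=P$). On a closed manifold with $b_1=0$, the same is true of logarithmic transformations and knot surgeries on null-homologous tori, and of regluing the neighborhood of a null-homologous surface of any genus, provided that $b_1$ remains zero (take $B=X$, and compare Euler characteristics). Some condition of this kind is needed. Baykur and Sunukjian~\cite{BS} showed that unrestricted surgeries on tori relate any two homeomorphic, closed, simply-connected four-manifolds.

Any two such manifolds also differ by a single cork twist (\cite{CFHS}, \cite{Matveyev}), and it is natural to ask whether one cork can serve for all pairs (see~\cite{AY}). Ladu~\cite{LaduUniversal} conjectured that no cork is universal in this sense. He proved this for a class of corks which includes Akbulut's. He also showed that a single twist along a fixed cork cannot relate all exotic pairs of manifolds with boundary. Earlier obstructions, due to Tange~\cite{Tange} and Yasui~\cite{Yasui}, fix the embedding of the piece to be reglued. Theorem~\ref{thm:Closed} shows that for closed four-manifolds no finite set of corks is universal, even if its members and their mirrors may be used any number of times, and even among pairs which are known to differ by cork twists.

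The manifolds in Theorem~\ref{thm:Closed} have infinite fundamental group. So Ladu's conjecture as he states it, for closed simply-connected manifolds up to diffeomorphism, is not settled here. In the simply-connected case we obtain the same conclusion if we either keep track of homology classes or allow a boundary. As we explain in Section~\ref{sec:Proof}, an inessential surgery on a closed manifold with $b_1=0$ induces an isometry of rational second homology.

\begin{theorem}
\label{thm:SimplyConnected}
Let $\List$ be a finite set of closed three-manifolds.
\begin{enumerate}
\item
\label{item:Rational}
For all sufficiently large $n$, the rational surface $R_n=\CP\# n\CPbar$ has a self-homeomorphism $\psi$ with the following property: no sequence of inessential surgeries along members of $\List$, followed by a diffeomorphism back to $R_n$, induces a non-zero power of $\psi_*$ on $H_2(R_n;\Q)$.
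\item
\label{item:Contractible}
There are homeomorphic, compact, contractible four-manifolds which are not $\List$-related.
\end{enumerate}
\end{theorem}

\begin{remark}
Ozsv\'ath and Szab\'o~\cite{OS} found obstructions to cutting four-manifolds along the circle bundle $Y(n,g)$ of Euler number $n$ over a surface of genus $g$. By Hantzsche's theorem~\cite{Hantzsche}, $Y(n,g)$ can embed in an integral homology ball only if $|n|\leq 1$, and then its first homology is torsion-free. So for each $g$, Part~(\ref{item:Contractible}) gives an exotic contractible pair which cannot be joined, through integral homology balls, by any surgeries along circle bundles of genus at most $g$.
\end{remark}

\begin{remark}
Morgan and Szab\'o~\cite{MS} proved that $h$-cobordisms between rational surfaces can have arbitrarily large complexity, measured by the excess intersections of the spheres in the middle level. An $h$-cobordism of bounded complexity acts by twisting protocorks from a finite list (see~\cite{LaduProto}, \cite{LaduComplexity}). These twists are inessential, since a protocork has the homology of a wedge of circles. Thus, for any bound, Part~(\ref{item:Rational}) gives $h$-cobordisms which cannot even be factored into ones whose complexity is within that bound.
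\end{remark}

Both theorems rest on an ``invariance theorem,'' Theorem~\ref{thm:Invariance}. It says that when $b_2^+=1$, an inessential surgery along $Y$ preserves all Seiberg-Witten invariants whose dimension exceeds a constant depending only on $Y$. The idea of using high-dimensional invariants of rational surfaces comes from~\cite{MS}. For twists of corks and protocorks, a statement of this type is due to Ladu~\cite{LaduProto}. To treat arbitrary $Y$, $P$ and $P'$, we use a system of local coefficients for which Floer homology has rank at most one in high degrees.

Because the constant does not grow with the number of surgeries, the invariance theorem can be applied in an infinite covering space, where a single surgery lifts to infinitely many. This is what yields closed examples. They are built by the reflection group method of Davis~\cite{Davis}, in the way it was applied to smooth structures by Davis, Hayden, Huang, Ruberman and Sunukjian~\cite{DHHRS}.

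Section~\ref{sec:Proof} begins with the invariance theorem, and then derives Theorems~\ref{thm:SimplyConnected} and~\ref{thm:Closed} from it.

\section{The Invariance Theorem}
\label{sec:Proof}

We first fix notation. Homology has rational coefficients unless others are shown, and for closed four-manifolds we identify $H_2$ with $H^2$.

Let $X$ be closed, with $b_1=0$ and $b_2^+=1$. Choose one component of the set of classes of positive square, and call it the forward cone. Each metric has a unique self-dual harmonic form $\omega$ of norm one whose class lies in this cone. The Seiberg-Witten equations for a $\SpinC$ structure $\spinc$, perturbed by a self-dual form $\eta$, have no reducible solutions if
$$2\pi c_1(\spinc)\cdot[\omega]+\int_X\eta\wedge\omega\neq 0.$$
The sign of this number defines two chambers. In each, the moduli space has even dimension
$$d(\spinc)=\frac{c_1(\spinc)^2-2\chi(X)-3\sigma(X)}{4},$$
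and we evaluate $U^{d(\spinc)/2}$ on it, where $U$ is the standard two-dimensional class. This gives integers $\SW^+_X(\spinc)$ and $\SW^-_X(\spinc)$, defined up to a common sign. The wall-crossing formula (\cite{KMthom}, \cite[Section~27.5]{KM}) states that
\begin{equation}
\label{eq:Wall}
\SW^+_X(\spinc)-\SW^-_X(\spinc)=\pm1\qquad\text{if }d(\spinc)\geq 0.
\end{equation}

Now let $X=Q\cup_Y P$ be closed with $b_1=0$, and let $X'=Q\cup_Y P'$ come from an inessential surgery. By (I-1) we have $H_1(X')=H_1(X'/B')=H_1(X/B)=0$. The map $H_2(X)\to H_2(X,Q)\cong H_2(P)^*$ is given by intersection with classes from $P$, so it vanishes. Hence $H_2(Q)\to H_2(X)$ is onto. Its kernel is the radical of the intersection form of $Q$, because the form of $X$ is non-degenerate. The same applies to $X'$, so we get a canonical isometry
\begin{equation}
\label{eq:Isometry}
H_2(X)\cong H_2(X').
\end{equation}
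We use it to match forward cones. If $\spinc\in\SpinC(X)$ and $\spinc'\in\SpinC(X')$ agree over $Q$, then their Chern classes correspond, and $d(\spinc)=d(\spinc')$. For any $\spinc$, the restriction $\spinc|_P$ is torsion, so (I-2) shows that such an $\spinc'$ exists.

\begin{theorem}
\label{thm:Invariance}
For each closed three-manifold $Y$ there is a constant $k(Y)\geq0$ with the following property. Let $X=Q\cup_Y P$ be closed, with $b_1=0$ and $b_2^+=1$, and let $X'=Q\cup_Y P'$ be obtained by an inessential surgery along $Y$, with either orientation. If $\spinc|_Q\cong\spinc'|_Q$ and $d(\spinc)\geq k(Y)$, then
$$\big(\SW^+_X(\spinc),\SW^-_X(\spinc)\big)=\pm\big(\SW^+_{X'}(\spinc'),\SW^-_{X'}(\spinc')\big).$$
\end{theorem}

The proof uses monopole Floer homology, and we recall what is needed from~\cite{KM}. Let $\spinct$ be a torsion $\SpinC$ structure on $Y$, and put $H=H^1(Y;\Z)$. Let $\Config$ be the blown-up configuration space of $(Y,\spinct)$ modulo gauge. Dividing only by the identity component of the gauge group gives a regular covering $\widetilde\Config\to\Config$ with group $H$. So each $\Q[H]$-module $M$ defines a local system on $\Config$, and there are rationally graded groups $\HMto_*(Y,\spinct;M)$ and $\HMbar_*(Y,\spinct;M)$ (\cite[Sections~22.6 and~28.3]{KM}). The complex for the first is generated by the irreducible and the boundary-stable critical points. The complex for the second is generated by the boundary-stable and the boundary-unstable ones.

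A cobordism induces a map on $\HMto$ once each relative homotopy class of configurations over it is given a weight. A weight is a linear map between the fibers of the local systems at the two ends, and the weights must be compatible with concatenation of paths (\cite[Section~23.3]{KM}). If the perturbed equations over a cobordism have no reducible solutions, there is also a map $\HMarrow$, from $\widehat{\mathit{HM}}$ of the incoming end to $\HMto$ of the outgoing end (\cite[Section~27.3]{KM}). We use two properties of this map.
\begin{enumerate}
\item[(F-1)] For a composite of cobordisms $W_1$ and $W_2$, with the composite weights,
$$\HMarrow(W_2\circ W_1)=\pm\HMto(W_2)\circ\HMarrow(W_1),$$
provided that there are no reducibles over $W_1$, nor over the composite with a neck of any length inserted.
\item[(F-2)] If $W$ is the complement of two balls in a closed manifold $X$, then the contribution of $\spinc$ to $\HMarrow(W)(1)$ is the Seiberg-Witten invariant of $\spinc$, in the chamber of the perturbation, times the standard generator of $\HMto_{d(\spinc)}(S^3)$.
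\end{enumerate}
See Theorem~3.5.3 and Sections~26.1 and~27.3--27.5 of~\cite{KM}. The composition law is stated there for $b_2^+(W_1)\geq2$. That hypothesis is used only to exclude reducibles from one-parameter families, which we will do directly.

For a subgroup $A\subset H$, let $M_A$ be the $\Q[H]$-module of functions $H\to\Q$ which are supported on finitely many cosets of $A$.

\begin{prop}
\label{prop:RankOne}
There is a number $j_0=j_0(Y,\spinct)$ so that, for all subgroups $A\subset H$ and all $j\geq j_0$,
$$\dim_\Q\HMto_j(Y,\spinct;M_A)\leq1.$$
\end{prop}

\begin{proof}
Let $\Jac$ be the torus of flat connections for $\spinct$; its fundamental group is $H$. Perturb the equations as in~\cite[Section~35.1]{KM}, so that the reducible critical points and trajectories lie over those of a Morse function on $\Jac$. There are finitely many irreducible critical points, and the gradings of the boundary-unstable ones are bounded above. So above some degree, which does not depend on the coefficients, both complexes are generated by the boundary-stable points and have the same differential. It is therefore enough to bound the rank of $\HMbar_j(Y,\spinct;M_A)$.

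Over each critical point in $\Jac$, the complex for $\HMbar$ has one generator in every second degree. Filter it by the Morse index in $\Jac$. By parity, no part of the differential preserves the index. The part which lowers it by one is the Morse differential of $\Jac$ (\cite[Sections~33.3 and~34.2]{KM}), with each trajectory weighted by its holonomy in the local system. This gives a spectral sequence converging to $\HMbar_*(Y,\spinct;M_A)$, with
$$E^2=H_*(\Jac;M_A)\otimes\Q[U,U^{-1}].$$
Now $M_A=\Q[H]\otimes_{\Q[A]}\Map(A,\Q)$. Let $a$ be the rank of $A$. By Shapiro's lemma and Poincar\'e duality for $A\cong\Z^a$,
$$H_p(\Jac;M_A)\cong H_p(A;\Map(A,\Q))\cong H^{a-p}(A;\Map(A,\Q)).$$
The module $\Map(A,\Q)$ is coinduced from the trivial group, so the last group is $\Q$ if $p=a$ and zero otherwise. Thus $E^2$ has rank at most one in each total degree.
\end{proof}

\vskip.3cm
\noindent{\bf Proof of Theorem~\ref{thm:Invariance}.}
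Orient $Y$ as the boundary of $Q$. Fix an identification of $\spinc|_Q$ with $\spinc'|_Q$, and let $\spinct$ be the restriction to $Y$, which is torsion. Removing balls gives cobordisms $Q^\circ$ from $S^3$ to $Y$, and $P^\circ$ from $Y$ to $S^3$. Let $X(T)$ be their composite, with a neck of length $T$. We use only the $\SpinC$ structures $\spinc|_Q$ and $\spinc|_P$ on the two pieces.

We begin by choosing perturbations. Since $H_2(Q)\to H_2(X)$ is onto, there is a closed two-form $\kappa$, compactly supported in the interior of $Q^\circ$, whose class lies in the forward cone. Perturb the equations by $\pm r\kappa^+$, in addition to the usual terms over the neck and the ends. Those terms are bounded on reducible configurations, in $L^2$ of each slice (\cite[Definition~10.5.1]{KM}).

Let $\omega$ be the forward self-dual harmonic form of norm one on $X(T)$. Its class vanishes on $Y$, since $H^2(X)\to H^2(P)$ is zero. Thus $\omega$ has no translation-invariant component over the neck, and it decays exponentially away from the two ends of the neck, uniformly in $T$. Pair the curvature equation with $\omega$. We find that a reducible solution can exist only if
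$$\big|(2\pi c_1(\spinc)\pm r[\kappa])\cdot[\omega]\big|\leq K,$$
where $K$ is independent of $T$ and $r$. The same holds over $Q^\circ$ with cylindrical ends, using its $L^2$ self-dual harmonic form (see~\cite{APS}). For large $r$, the class $r[\kappa]\pm2\pi c_1(\spinc)$ lies in the forward cone and has square greater than $K^2$. The reverse Cauchy-Schwarz inequality then rules out reducibles, for all $T$. This remains true as the additional terms are scaled to zero, so the two signs give the two chambers of $X$. We take $r$ so large that all this holds for $X'$ too.

Next we choose weights. Let $A$ and $A_P$ be the images of $H^1(Q;\Z)$ and $H^1(P;\Z)$ in $H$. As $b_1(X)=0$, the Mayer-Vietoris sequence shows that $A\cap A_P=0$. The fiber of the local system $M_A$ at a point of $\Config$ consists of the functions on its preimage in $\widetilde\Config$ which are supported on finitely many $A$-orbits.

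The limit on $Y$ of a solution over $Q^\circ$ is well-defined in $\widetilde\Config$ up to the action of $A$. Weight the solution by the characteristic function of this $A$-orbit. The two perturbations then give classes
$$y_\pm=\HMarrow(Q^\circ)(1)\in\HMto_j(Y,\spinct;M_A)$$
of the same degree $j$, and these depend only on data over $Q$. In the same way, a solution over $P^\circ$ determines an $A_P$-orbit. Weight it by the functional which sums a function over that orbit. This sum is finite, since an $A_P$-orbit meets each $A$-orbit at most once. Both systems of weights are compatible with concatenation of paths. In particular we get a linear map
$$\HMto(P^\circ)\colon\HMto_*(Y,\spinct;M_A)\longrightarrow\HMto_*(S^3;\Q).$$

Consider solutions over the two pieces with the same limit in $\Config$, and let $h\in H$ carry a point of one orbit to a point of the other. They glue to a configuration in the $\SpinC$ structure $\spinc\pm\delta h$, where $\delta\colon H\to H^2(X;\Z)$ is the coboundary map. The kernel of $\delta$ is $A+A_P$. So this $\SpinC$ structure is $\spinc$ exactly when the two orbits meet, and in that case they meet in a single point. The composite weight is therefore one for $\spinc$, and zero for all other $\SpinC$ structures. By (F-1) and (F-2), there is a linear functional $\lambda$ with
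$$\lambda(y_\pm)=\SW^\pm_X(\spinc).$$
Using $P'$ in place of $P$, we get a functional $\lambda'$ with $\lambda'(y_\pm)=\SW^\pm_{X'}(\spinc')$.

Finally, we estimate $j$. The map $\HMto(P^\circ)$ takes degree $j$ to degree $d(\spinc)$. Up to a term $\pm b_1(Y)/2$, its degree is $(c_1^2-2\chi-3\sigma)/4$, evaluated on $P^\circ$. The intersection form of $P$ vanishes, so $c_1^2=\sigma=0$, and $H_2(Y)\to H_2(P)$ is onto. Also $H^1(P)\to H^1(Y)$ is injective, so $b_3(P)=0$. Thus $b_1(P)$ and $b_2(P)$ are at most $b_1(Y)$, and $|j-d(\spinc)|$ is bounded in terms of $Y$ alone.

Since $Y$ has finitely many torsion $\SpinC$ structures, we can choose $k(Y)\geq0$ so that $d(\spinc)\geq k(Y)$ implies $j\geq j_0$, for both orientations. By Proposition~\ref{prop:RankOne}, the classes $y_+$ and $y_-$ then satisfy a non-trivial linear relation. Applying $\lambda$ and $\lambda'$, we see that the two pairs of invariants lie on one line through the origin in $\Q^2$. By Equation~\eqref{eq:Wall}, the entries of each pair differ by $\pm1$. So the pairs agree up to sign.
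\qed
\vskip.3cm

To apply Theorem~\ref{thm:Invariance} we need one standard vanishing result. Let $Z$ be closed, with $b_1=0$ and $b_2^+=1$, and let $v\in H_2(Z)$ be a non-zero class of square zero. Choose the forward cone to contain $v$ in its closure. If $c_1(\spinc)\cdot v\neq0$, write $\SW^v_Z(\spinc)$ for the invariant whose superscript is the sign of $c_1(\spinc)\cdot v$.
\begin{enumerate}
\item[(V)] If a non-zero multiple of $v$ is represented by an embedded sphere, then $\SW^v_Z(\spinc)=0$ whenever $c_1(\spinc)\cdot v\neq0$.
\end{enumerate}
Indeed, when we stretch along the boundary $S^1\times S^2$ of a neighborhood of the sphere, the moduli space becomes empty, while the ray through $[\omega]$ converges to the ray through $v$ (see~\cite{KMthom}, \cite{LiLiu}).

From now on, fix the finite set $\List$. Fix $k$ so that $k\geq k(Y)$ for all $Y\in\List$ and for $Y=S^3$. Call the pair $(Z,v)$ \emph{obstructed} if there is a $\SpinC$ structure with
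$$d(\spinc)\geq k,\qquad c_1(\spinc)\cdot v\neq0,\qquad \SW^v_Z(\spinc)\neq0.$$
By (V), no non-zero multiple of $v$ is then represented by a sphere. By Theorem~\ref{thm:Invariance}, an obstructed pair remains obstructed after an inessential surgery along a member of $\List$, if we transport $v$ by~\eqref{eq:Isometry}. It also remains obstructed after connected sum with a homology sphere, which is an inessential surgery along $S^3$.

Choose $m$ with $2m-2\geq k$, and put $R=R_{8m+2}$. In the usual basis $e_0,\ldots,e_{8m+2}$, where $e_0^2=1$, let
$$F=e_0-e_1,\qquad c=(2m+1)e_0-(2m-1)e_1-e_2-\cdots-e_{8m+2}.$$
The class $F$ is represented by a sphere of square zero. So by (V) and Equation~\eqref{eq:Wall}, if $d(\spinc)\geq0$ and $c_1(\spinc)\cdot F\neq0$, then
\begin{equation}
\label{eq:Rational}
\SW^+(\spinc)=0\quad\text{if and only if}\quad c_1(\spinc)\cdot F>0,
\end{equation}
both for $R$ and for its blow-ups.

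The class $c$ is characteristic, with $c^2=-1$ and $c\cdot F=2$. The corresponding $\SpinC$ structure $\spinc$ has $d(\spinc)=2m-2$. The reflection $\phi(x)=x+2(x\cdot c)c$ preserves the lattice and the forward cone, and it exchanges $F$ with
$$v=F+4c.$$
Since $c\cdot v=-2$, we have $\SW^v_R(\spinc)=\SW^-_R(\spinc)=\pm1$. Thus $(R,v)$ is obstructed.

By Wall~\cite{Wall}, $\phi$ is induced by an $h$-cobordism from $R$ to itself. The cork theorem (\cite{CFHS}, \cite{Matveyev}, \cite{Kirby}) then gives a cork $(C,\tau)$ in $R$, built from handles of index at most two, and a diffeomorphism from
$$R'=(R-\mathrm{int}\,C)\cup_\tau C$$
to $R$ which induces $\phi$. Here the homology of $R'$ is identified with that of $R$ through the complement of $C$. Hence in $R'$ the class $v$ is represented by an embedded sphere $S$.

\vskip.3cm
\noindent{\bf Proof of Theorem~\ref{thm:SimplyConnected}.}
The lattice $c^\perp$ is indefinite and unimodular, so it contains a non-zero class $f$ of square zero. As $c\cdot F\neq0$, this class is not proportional to $F$, and so $f\cdot F\neq0$. The classes $c_j=c+4jf$, for $j\in\Z$, are characteristic of square $-1$. The numbers $c_j\cdot F=2+4j(f\cdot F)$ are never zero, and they change sign exactly once as $j$ increases.

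Reflection in $c_i$ sends $c_j$ to $-c_{2i-j}$. So reflection in $c_0$ followed by reflection in $c_1$ sends $c_j$ to $c_{j+2}$, and it preserves the forward cone. For $n\geq8m+2$, extend this isometry to $R_n$ by fixing the new exceptional classes, and add the sum of those classes to each $c_j$. This does not change the dimension $2m-2$. By Freedman's theorem~\cite{Freedman}, the isometry is induced by a homeomorphism $\psi$.

Suppose that a sequence of surgeries as in Part~(\ref{item:Rational}) induces $\psi_*^i$. Apply Theorem~\ref{thm:Invariance} at each step, and~\eqref{eq:Rational} at the two ends. We find that $c_j\cdot F$ and $c_{j+2i}\cdot F$ have the same sign for all $j$. This forces $i=0$.

For Part~(\ref{item:Contractible}), note that $\tau$ does not extend to a diffeomorphism of $C$, since $v$ is represented by a sphere in $R'$ but not in $R$. For such a cork, Akbulut and Ruberman (\cite[proof of Theorem~A]{AR}, see also~\cite[Section~4]{LaduUniversal}) construct a homology cobordism $W$ from $\partial C$ to a three-manifold $L$, and a cobordism $W^\dagger$ from $L$ back to $\partial C$, with these properties:
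\begin{itemize}
\item the composite $W\cup_L W^\dagger$ is a product cobordism;
\item each diffeomorphism of $L$ extends to one of $W^\dagger$ which is the identity on $\partial C$;
\item the manifolds $V=C\cup W$ and $V'=C\cup_\tau W$ are contractible.
\end{itemize}
By~\cite{Freedman}, $V$ and $V'$ are homeomorphic. Attaching $W^\dagger\cup(R-\mathrm{int}\,C)$ to them gives $R$ and $R'$ respectively. If $V$ and $V'$ were $\List$-related, the same surgeries would turn $R$ into a manifold with a diffeomorphism to $R'$ which is the identity on $R-\mathrm{int}\,C$. Then $(R',v)$ would be obstructed, contradicting the existence of $S$.
\qed
\vskip.3cm

For the closed examples, we first cut out a small piece of $R$ which carries both the cork and the class $v$.

\begin{prop}
\label{prop:Chamber}
There is a compact, simply-connected, codimension-zero submanifold $E\subset R$ with connected boundary, which contains $C$ in its interior and has the following properties. The group $H_2(E;\Z)$ is infinite cyclic, generated by $v$. In the manifold $E'$ obtained from $E$ by twisting $C$, this generator is represented by an embedded sphere. Both $E$ and $E'$ embed in homology four-spheres.
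\end{prop}

\begin{proof}
We construct $E'$ inside $R'$, by the handle argument from the proof of the cork theorem. Let $C'\subset R'$ be the reglued cork. After an isotopy, $S$ meets $C'$ in a non-empty collection of disks parallel to cocores of two-handles. Let $E_0$ be the union of $C'$ and a tubular neighborhood of $S$. It is built from handles of index at most two. Collapsing $C'$ shows that it has the homotopy type of a wedge of $S$ and some circles.

Extend $E_0$ to a handle decomposition of $R'$ with no further zero-handles, and let $E_1$ be the union of $E_0$ with the new one-handles. Then $\pi_1(E_1)$ is free, say on $x_1,\ldots,x_q$, and $\pi_1(\partial E_1)$ maps onto it. As $R'$ is simply-connected, each $x_i$ is a product of conjugates of the attaching curves of the remaining two-handles and their inverses. So we can introduce a cancelling pair of a two-handle and a three-handle, and slide the new two-handle over the others until its attaching curve represents $x_i$. Let $E'$ be the union of $E_1$ with these $q$ new two-handles. It is simply-connected, has connected boundary, and has the homology of $S$. Untwisting the cork gives $E\subset R$, with the same boundary, fundamental group and homology.

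The complement in $E'$ of a tubular neighborhood of $S$ is a homology cobordism from $S^1\times S^2$ to $\partial E$. Fill in $S^1\times S^2$ with $S^1\times D^3$, and call the result $E''$. It has the homology of a circle. The maps $H_1(\partial E;\Z)\to H_1(E'';\Z)$ and $H_2(\partial E;\Z)\to H_2(E;\Z)$ are isomorphisms, and the second remains one with $E'$ in place of $E$. By the Mayer-Vietoris sequence, $E\cup-E''$ and $E'\cup-E''$ are homology spheres.
\end{proof}

We now recall the reflection group construction (\cite{Davis}; see~\cite[Section~3]{DHHRS} for the smooth version). A flag triangulation of $\partial E$ determines an infinite right-angled Coxeter group $G$, and a smooth open four-manifold $D$ on which $G$ acts smoothly and properly, with fundamental domain $E$. The translates of $E$, which we call tiles, are permuted simply transitively. They can be ordered so that each meets the union of its predecessors in a three-disk in the boundary. Thus each compact subset of $D$ lies in the interior of a finite union of tiles which is a boundary connected sum of copies of $\pm E$. (This identification is piecewise linear, which suffices, since piecewise linear four-manifolds have unique smoothings.) In particular $D$ is simply-connected, and $H_2(D)$ has a basis with one element for each tile.

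The group $G$ has a subgroup $\Gamma$ of finite index which embeds in a right-angled Artin group~\cite{HW}. Therefore $\Gamma$ is residually torsion-free nilpotent~\cite{DK}. This has three consequences: $\Gamma$ acts freely on $D$; every non-trivial finitely generated subgroup of $\Gamma$ maps onto $\Z$; and, since $\Gamma$ is finitely generated and residually finite, every surjection $\Gamma\to\Gamma$ is an isomorphism. By passing to a smaller subgroup, we arrange that $\Gamma$ preserves orientation and has index at least $N$.

\vskip.3cm
\noindent{\bf Proof of Theorem~\ref{thm:Closed}.}
The closed manifold $D/\Gamma$ contains $[G:\Gamma]$ disjoint copies of $\pm C$, one in each tile. For $i=0,\ldots,N$, let $X_i$ be obtained by twisting all but $i$ of them. We will recover $i$ from an invariant of inessential surgeries.

Let $X$ be a closed four-manifold with a surjection $\rho\colon\pi_1(X)\to\Gamma$, and let $\Cover$ be the corresponding cover. Call a linear functional $\ell\colon H_2(\Cover)\to\Q$ \emph{admissible} if for each pre-compact open set $O\subset\Cover$ there are an obstructed pair $(Z,w)$ and an embedding $\iota\colon O\to Z$, of either orientation, with
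$$\iota_*(\alpha)=\ell(\alpha)\,w\qquad\text{for all }\alpha\in H_2(O).$$
By (V), an admissible functional vanishes on every embedded sphere. The intersection of the kernels of all admissible functionals is invariant under $\Gamma$. Let $\mathcal H(X,\rho)$ be the quotient of $H_2(\Cover)$ by this intersection, and put
$$\beta(X,\rho)=\dim_\Q\big(\Q\otimes_{\Q[\Gamma]}\mathcal H(X,\rho)\big).$$

We claim first that $\beta(X_i,\rho)=i$ for every $\rho$. Since $\pi_1(X_i)\cong\Gamma$, the map $\rho$ is an isomorphism. So $\Cover_i$ is the universal cover, which is obtained from $D$ by replacing $E$ with $E'$ in all but $i$ orbits of tiles. The class of each twisted tile is represented by a sphere, and so is killed by all admissible functionals.

Now fix an untwisted tile, and let $\ell$ be its coefficient. Following~\cite{DHHRS}, we dispose of the other tiles by embedding them separately. Each pre-compact open set lies in a boundary connected sum of the chosen tile with finitely many copies of $\pm E$ and $\pm E'$. By Proposition~\ref{prop:Chamber}, this sum embeds in the connected sum $Z$ of $R$ with finitely many homology spheres, so that the chosen tile goes to $E\subset R$ and the others go into the homology spheres. The pair $(Z,v)$ is obstructed, and the embedding induces $\alpha\mapsto\ell(\alpha)v$. So $\ell$ is admissible. It follows that the untwisted tiles form a basis of $\mathcal H(X_i,\rho)$. This is a free $\Q[\Gamma]$-module of rank $i$, which proves the claim.

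We claim next that if $X'$ is obtained from $X$ by an inessential surgery along a member of $\List$, then there is a surjection $\rho'\colon\pi_1(X')\to\Gamma$ with $\beta(X',\rho')=\beta(X,\rho)$.

Since $b_1(B)=0$, the image of $\pi_1(B)$ in $\Gamma$ does not map onto $\Z$, and so is trivial. Thus $\rho$ factors through $\pi_1(X/B)=\pi_1(X'/B')$, and this defines $\rho'$. The preimage of $B$ in $\Cover$ is a locally finite family of disjoint copies of $B$, and $\Cover'$ is obtained by performing the surgery in each of them. Let $\widetilde Q$ be the preimage of $X-\mathrm{int}\,P$, which lies in both covers. Classes from a lift of $P$ or $P'$ vanish in the corresponding lift of $B$ or $B'$. So, as in the derivation of~\eqref{eq:Isometry}, $H_2(\widetilde Q)$ maps onto both $H_2(\Cover)$ and $H_2(\Cover')$.

Let $\ell$ be admissible for $\Cover$. Call a pre-compact open set $O'\subset\Cover'$ saturated if it contains every lift of $B'$ which it meets. By local finiteness, every compact set lies in a saturated one. For such an $O'$, the group $H_2(O'\cap\widetilde Q)$ maps onto $H_2(O')$, for the same reason as above.

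Let $O\subset\Cover$ be the open set corresponding to $O'$, and choose $(Z,w)$ and $\iota\colon O\to Z$ as in the definition of admissibility. In $Z$, perform the surgery in the finitely many copies of $B$ which lie in $\iota(O)$, one at a time. Each of these surgeries is inessential, because (I-1) and (I-2) refer only to $B$ and $B'$. We obtain an obstructed pair $(Z',w')$ and an embedding $\iota'\colon O'\to Z'$. By the definition of the isometry~\eqref{eq:Isometry},
\begin{equation}
\label{eq:Transport}
\iota'_*(\alpha)=\ell(\alpha)\,w'\qquad\text{for all }\alpha\in H_2(O'\cap\widetilde Q).
\end{equation}
If a class $\alpha\in H_2(\widetilde Q)$ vanishes in $\Cover'$, then it is represented by a cycle which bounds in some saturated $O'$, and Equation~\eqref{eq:Transport} gives $\ell(\alpha)=0$. So the pull-back of $\ell$ to $H_2(\widetilde Q)$ descends to a functional on $H_2(\Cover')$. By Equation~\eqref{eq:Transport} again, this functional is admissible.

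The inverse of an inessential surgery is inessential, so the argument can be reversed. Hence the admissible functionals of the two covers pull back to the same set of functionals on $H_2(\widetilde Q)$. It follows that $\mathcal H(X,\rho)\cong\mathcal H(X',\rho')$ as $\Q[\Gamma]$-modules, which proves the second claim.

Together, the two claims show that $X_i$ and $X_j$ are $\List$-related only if $i=j$.
\qed

\subsection{Final Remarks}

At the end of~\cite{OS}, the vanishing theorem for circle bundles is interpreted as a differential in a spectral sequence, relating the irreducible critical manifold to the torus of reducibles. That differential occurs in low degrees, and computing it requires an explicit description of the moduli spaces. Proposition~\ref{prop:RankOne} concerns the opposite range of degrees, where only the reducibles contribute. This is why it applies to every three-manifold, with no knowledge of the irreducible solutions.

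The same feature explains why the method stops short of closed simply-connected manifolds up to diffeomorphism. It detects a change of smooth structure only through invariants of large dimension. For $b_2^+>1$, the simple type conjecture predicts that there are none. For $b_2^+=1$, the manifolds $R$ and $R'$ used above are diffeomorphic, and they differ only in the position of the class $v$. To settle Ladu's conjecture by Theorem~\ref{thm:Invariance}, one would need, for each $k$, a homeomorphic pair with $b_2^+=1$ whose invariants of dimension at least $k$ are not matched by any isometry.

\end{document}
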